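# A direct sum theorem and an XOR lemma for randomized parity decision trees

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\mathsf R(\cdot)$ denote bounded-error randomized parity decision tree complexity. For any non-constant partial Boolean function $f$ and any $k\ge2$, we show that computing $k$ instances of $f$ takes $\Omega\big(k\,\mathsf R(f)/\log^3(k\,\mathsf R(f))\big)$ parity queries. This answers the direct sum question of Besselman, Göös, Guo, Maystre and Yuan up to polylogarithmic factors. Direct sum theorems in this model were previously known only for lower bounds proved by discrepancy or under product distributions. We prove the same bound for computing just the XOR of the $k$ answers, whenever $f$ is total and not affine, or $\mathsf R(f)$ exceeds an absolute constant.

Both results follow from a simulation theorem that holds for every input distribution. A tree of depth $C$ on $k$ independent inputs can be simulated on a random one of them with $O(1+(C/k)\log k\log^2(2C))$ queries. The simulation rests on a mixing theorem for sums in $\mathbb F_2^N$, which we derive from the polynomial Freiman–Ruzsa theorem.

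## 1 Introduction

For a Boolean function $f$ on $\{0,1\}^n$, define
$$f^k(x_1,\dots,x_k)=(f(x_1),\dots,f(x_k)),\qquad f^{\oplus k}(x_1,\dots,x_k)=f(x_1)\oplus\dots\oplus f(x_k).$$
The direct sum problem asks whether $f^k$ is about $k$ times as hard as $f$. We consider this problem for parity decision trees, which may query the parity of any set of input bits at unit cost. Write $\mathsf R(f)$ for the least depth of a randomized parity decision tree that computes $f$ with error $1/3$. Solving the instances separately, with error reduction, gives $\mathsf R(f^k)\in O(k\log k\cdot \mathsf R(f))$.

For ordinary decision trees, a direct sum theorem [JKS10] and an XOR lemma [BKLS23] are known. There, each query belongs to one instance and can be charged to it. For randomized communication, Barak et al. [BBCR13] proved a direct sum theorem with growth $\sqrt k$, up to logarithmic factors, by compressing protocols. Parity decision trees lie between these two models, but neither argument transfers. One parity query can involve all $k$ instances, and a compressed protocol need not be a parity decision tree.

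Besselman, Göös, Guo, Maystre and Yuan [BGGMY25] proved the first direct sum theorems in this model:
$$\mathsf R(f^k)\in\Omega(k\cdot\mathsf{disc}(f))\qquad\text{and}\qquad \mathsf R(f^k)\in\Omega\big(k\cdot \mathsf D^\times(f)/\log n\big).$$
Here $\mathsf{disc}$ is the discrepancy bound, and $\mathsf D^\times$ is the best lower bound obtainable from a distribution with independent input bits. As they show, either measure can be exponentially smaller than $\mathsf R(f)$. Their main open question is whether $\mathsf R(f^k)\in\Omega(k\cdot\mathsf R(f))$ for all $f$. To our knowledge, no general bound was known even with $k$ replaced by a small power of $k$. We prove the conjectured linear growth up to polylogarithmic factors.

**Theorem 1 (Main Theorem).** *For any non-constant partial Boolean function $f$ and any $k\ge2$,*
$$\mathsf R(f^k)\in\Omega\left(\frac{k\cdot\mathsf R(f)}{\log k\cdot\log^2(k\,\mathsf R(f))}\right).$$

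The loss does not depend on the input length $n$. We do not remove it, so the question with a constant-factor loss is not decided here.

Theorem 1 comes from a distributional statement, which applies to relations and only requires the answers to be correct on average. Let $\mathsf D^\mu_\varepsilon(f)$ be the least depth of a parity decision tree with error at most $\varepsilon$ under $\mu$.

**Theorem 2.** *Let $f\subseteq\{0,1\}^n\times\mathcal O$ be a relation, $\mu$ any distribution on $\{0,1\}^n$, $k\ge2$ and $0<\varepsilon<1/2$. Suppose that a parity decision tree of depth $C\ge1$, run on $x\sim\mu^k$, outputs $(o_1,\dots,o_k)$ with $\frac1k\sum_i\Pr[(x_i,o_i)\notin f]\le\varepsilon_0$. Then*
$$\mathsf D^\mu_{\varepsilon_0+\varepsilon}(f)\in O\left(\frac1\varepsilon\Big(1+\frac Ck\cdot\log k\cdot\log^2\frac C\varepsilon\Big)\right).$$

We also prove an XOR lemma. Some hypothesis on $f$ is needed, because an XOR of parities costs one query.

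**Theorem 3.** *Let $k\ge2$. Suppose that $f$ is total and not affine, or that $f$ is partial and $\mathsf R(f)$ exceeds an absolute constant. Then*
$$\mathsf R(f^{\oplus k})\in\Omega\left(\frac{k\cdot\mathsf R(f)}{\log k\cdot\log^2(k\,\mathsf R(f))}\right).$$

In particular, $\mathsf R(f^{\oplus k})\in\tilde\Theta(k\cdot\mathsf R(f))$ for every total Boolean function that is not affine.

### 1.1 Proof Technique

Let $T$ be a tree of depth $C$ on $k$ independent blocks. Given one real input $y$, we treat it as a random block $i$ and walk down $T$. We sample the answers ourselves whenever they say almost nothing about $y$, and query $y$ otherwise. Simulations of this kind appear in [GLSS18] for ordinary decision trees and in [BGGMY25] for parity trees under product distributions. The problem is to decide which queries must be made when $\mu$ has no product structure.

The answers seen so far form a vector $Y_1+\dots+Y_k$, where $Y_j$ is a linear image of block $j$. We maintain a subspace $U$ of the span of the queries. For each parity in $U$, we reveal the contribution of every block separately. We enlarge $U$ whenever this costs at most $2L$ bits of total entropy per new dimension, where $L$ is polylogarithmic. This rule is an entropic relative of density restoration in lifting theorems [GPW17].

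Since $\dim U\le C$, an average block reveals about $2LC/k$ bits. Such a block can be served with about that many parity queries. It remains to show that nothing else about the block is learned.

#### 1.1.1 Spreadness and mixing

Once $U$ cannot be enlarged, every $a$ further dimensions carry at least $2La$ bits of entropy, summed over the blocks. Theorem 9 says that the sum over a random half of the blocks is then almost uniform on the unrevealed part. So each half masks the other.

Our proof of Theorem 9 builds on the entropic polynomial Freiman–Ruzsa theorem of Gowers, Green, Manners and Tao [GGMT25] and on subsequent work. Doron and Goodman [DG26] show that spreadness, measured by collision entropy, grows by a constant factor under doubling. Cohen and Zakharov [CZ25] and Park [Par26] show that Shannon entropy nearly doubles after a small subspace is factored out. Our Claim 16 is a variant of Park's Theorem 8.2 with leading constant $2$ in place of $320$, and its proof uses their fibring and subspace-sampling arguments.

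Near-doubling brings the entropy rate up to a constant, but we need the sum to be within inverse-polynomial distance of uniform. To get there with polylogarithmic overhead, we prove near-doubling from a list of properties that is symmetric under exchanging sums with fibres. The dual statement then handles high entropy rates.

#### 1.1.2 Adaptivity

Mixing is a statement about a fixed linear map, whereas $T$ chooses its queries after seeing earlier answers. A naive induction doubles the error in each round. We instead bound the probability that one half of the blocks is the first to behave atypically. Until that moment the other half masks it, so the errors of the rounds only add up.

## 2 Preliminaries

Logarithms and entropies are in base $2$. We write $\mathrm{TV}$ for total variation distance and identify $\{0,1\}^n$ with $\mathbb F_2^n$.

A *parity decision tree* is a binary tree whose internal nodes query linear forms of the input. A randomized tree is a distribution over such trees, and its depth is their maximum depth. For a partial function $f$, correctness is required only on its domain, and all input distributions are supported there. We write $\mathsf R_\varepsilon$ for the complexity with error $\varepsilon$, so $\mathsf R=\mathsf R_{1/3}$.

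**Fact 4 (Minimax and error reduction).** *For a partial Boolean function $f$, we have $\mathsf R_\varepsilon(f)=\max_\mu\mathsf D^\mu_\varepsilon(f)$ and $\mathsf R(f)\in O(\mathsf R_{4/9}(f))$.*

Let $G$ be a finite-dimensional vector space over $\mathbb F_2$. We identify a subspace with the uniform distribution on it. The *Ruzsa distance* between distributions $p,p'$ on $G$ is
$$d(p,p')=H(x+x')-\tfrac12H(x)-\tfrac12H(x'),$$
where $x\sim p$ and $x'\sim p'$ are independent. It is invariant under translation of either argument and satisfies the triangle inequality. We use two results from [GGMT25], Theorem 1.8 and Lemma A.2 there.

**Fact 5 (Entropic polynomial Freiman–Ruzsa).** *For any distributions $p,p'$ on $G$, there is a subspace $V$ with $d(p,V)\le6\,d(p,p')$.*

**Fact 6 (Entropic Balog–Szemerédi–Gowers).** *For any jointly distributed $a,b\in G$,*
$$\mathbb E_{c\sim a+b}\;d\big((a\mid a+b=c),(b\mid a+b=c)\big)\le3I(a;b)+2H(a+b)-H(a)-H(b).$$

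## 3 Spread Sources

Let $N=\dim G$. We will work with random vectors that come with side information.

**Definition 1 (Source).** A *source* on $G$ is a finitely supported probability distribution over distributions on $G$, which are called its *components*. Components that are translates of each other are identified. If $x\in G$ and $z$ are jointly distributed, $(x\mid z)$ is the source whose components are the laws of $x$ given the values of $z$.

For $X=(x\mid z)$ and $Y=(y\mid z')$, with the two pairs independent, define
$$h(X)=H(x\mid z),\qquad h^*(X)=N-h(X),$$
$$X\vee Y=(x+y\mid z,z'),\qquad X\wedge Y=(x\mid x+y,z,z').$$
We write $X\preceq Y$ if $X$ arises from $Y$ by conditioning on more side information. Equivalently, each component of $Y$ is split as a convex combination of distributions.

The operations $\vee$ and $\wedge$ are the two polar transforms of Arıkan [Arı09]. Let $mX$ and $X^{\wedge m}$ denote the $m$-fold $\vee$ and the $m$-fold $\wedge$ of $X$. An empty $\vee$ is the zero subspace. A *mixture* of sources is a convex combination of them, so the choice of source becomes part of the side information. Put
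$$d(X,Y)=\tfrac12\big(h(X\vee Y)-h(X\wedge Y)\big),\qquad \sigma(X)=h(2X\wedge2X)-h(2(X\wedge X)).$$
By (P2) below, $d(X,Y)$ is the average Ruzsa distance between components of $X$ and of $Y$.

**Claim 7.** *Sources have the following properties.*

- **(P1)** *The operations $\vee,\wedge$ are commutative, associative and monotone, and $X\wedge Y\preceq X\preceq X\vee Y$. The function $h$ is monotone and takes values in $[0,N]$.*
- **(P2)** $h(X\vee Y)+h(X\wedge Y)=h(X)+h(Y)$.
- **(P3)** $(X\wedge X')\vee(Y\wedge Y')\preceq(X\vee Y)\wedge(X'\vee Y')$.
- **(P4)** *On subspaces, $\vee$, $\wedge$ and $h$ are sum, intersection and dimension. Also $X\vee0=X=X\wedge G$. Each of $\vee,\wedge,h$ is affine in each argument with respect to mixtures.*
- **(P5)** *For a subspace $V$, the sources of the form $X\vee V$ are the sources on $G/V$, and those of the form $X\wedge V$ are the sources on $V$. Both identifications respect $\preceq$, $\vee$, $\wedge$, mixtures and subspaces. The first preserves $h^*$ and the second preserves $h$.*
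- **(P6)** *For each $X$ there is a source $M$ with $2(X\wedge X)\preceq M\preceq2X\wedge2X$. It is a mixture of sources $M_\omega$ for which there are subspaces $K_\omega$ with $\mathbb E_\omega\,d(M_\omega,K_\omega)\le18\sigma(X)$.*

The proof is in Appendix A. We often use the *gain*
$$g(X,Y):=h(X\vee Y)-h(Y)=h(X)-h(X\wedge Y).\tag{1}$$
The two expressions show that $g$ is non-negative, non-decreasing in $X$ and non-increasing in $Y$. Also $2d(X,Y)=g(X,Y)+g(Y,X)$. Hence for every source $W$,
$$h(X\vee W)-h(Y\vee W)\le g(X,Y\vee W)\le g(X,Y)\le2d(X,Y).\tag{2}$$

**Definition 2 (Spread and evasive sources).** A source $X$ is *$\delta$-spread* if $g(X,V)\ge\delta\,h^*(V)$ for every subspace $V$. It is *$\theta$-evasive* if $h(X\wedge V)\le\theta\,h(V)$ for every subspace $V$.

Thus $X$ is $\delta$-spread when its image in every quotient $G/V$ has entropy rate at least $\delta$. Spreadness passes to quotients and upwards in $\preceq$. Evasiveness passes downwards in $\preceq$.

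### 3.1 Duality

Consider the exchange
$$\vee\leftrightarrow\wedge,\qquad\preceq\;\leftrightarrow\;\succeq,\qquad h\leftrightarrow h^*,\qquad0\leftrightarrow G,\qquad G/V\leftrightarrow V.$$
It fixes $d$ and $\sigma$, and it maps each of (P1)–(P6) to itself. Therefore, any statement deduced from (P1)–(P6) alone remains true after the exchange. This formal symmetry parallels the duality of channels in [Ren18].

The dual of being $\delta$-spread is that $h(V)-h(X\wedge V)\ge\delta\,h(V)$ for all $V$. This is the same as being $(1-\delta)$-evasive.

**Claim 8.** *There is an absolute constant $\delta_0\in(0,1/2)$ such that for every $\delta\in(0,1]$, some $m\in O(\delta^{-1}\log(2/\delta))$ has the following properties.*

1. *If $X$ is $\delta$-spread, then $mX$ is $\delta_0$-spread.*
2. *If $W$ is $(1-\delta)$-evasive, then $W^{\wedge m}$ is $(1-\delta_0)$-evasive.*

Appendix B deduces part 1 from (P1)–(P6) alone. Part 2 is its dual.

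## 4 Spreadness and Mixing

**Theorem 9 (Mixing Theorem).** *There is an absolute constant $c_1$ with the following property. Let $k\ge2$, $N\ge1$, $0<\xi\le1/2$ and $L\ge c_1\log k\cdot\log^2(N/\xi)$. Let $X_1,\dots,X_k$ be sources on a space $G$ of dimension at most $N$, and suppose that*
$$\sum_{j=1}^k g(X_j,V)\ge L\cdot h^*(V)\quad\text{for every subspace }V.$$
*Then for a uniformly random $S\subseteq[k]$, we have $\mathbb E_S\,h^*\big(\bigvee_{j\in S}X_j\big)\le\xi$.*

We first prove two claims. The hypotheses of each pass to quotients, so it suffices to prove the stated bound on $h^*$ in $G$ itself. In both proofs $N=\dim G$.

**Claim 10.** *If $X$ is $\delta_0$-spread, then $h^*(2X\vee V)\le(1-\delta_0/14)\,h^*(X\vee V)$ for every subspace $V$.*

*Proof.* Let $\Delta=d(X,X)=h(2X)-h(X)$. By averaging, $X$ has a component $p$ with $d(X,p)\le\Delta$, and then a component $p'$ with $d(p,p')\le\Delta$. Fact 5 and the triangle inequality give a subspace $K$ with $d(X,K)\le7\Delta$.

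Spreadness gives $g(X,K)\ge\delta_0(N-h(K))$. Also $g(K,X)\ge\max\{0,h(K)-h(X)\}\ge\delta_0(h(K)-h(X))$. Adding these, $14\Delta\ge\delta_0\,h^*(X)$. Finally, $h^*(2X)=h^*(X)-\Delta$. ∎

**Claim 11.** *There is an absolute constant $c>0$ with the following property. Let $Z$ be $(1-\delta_0/2)$-spread and $W$ be $(1-\alpha)$-spread, where $0<\alpha\le1/2$. Then for every subspace $V$,*
$$h^*(Z\vee W\vee V)\le\alpha\Big(1-\frac c{\log(2/\alpha)}\Big)h^*(V).$$

*Proof.* We bound $h^*(Z\vee W)$. We know that $h^*(W)\le\alpha N$. Taking $c\le1/4$, we may assume that $h^*(W)\ge\frac34\alpha N$.

Choose a subspace $V$ maximizing $h^*(W\vee V)-\frac\alpha2h^*(V)$. The maximum is at least $\alpha N/4$, by comparison with the zero subspace. It is at most $\frac\alpha2h^*(V)$, by the spreadness of $W$. So $N':=\dim(G/V)\ge N/2$.

Let $W',Z'$ be the images of $W,Z$ in $G/V$. By maximality, every subspace $K$ of $G/V$ satisfies $h(W'\vee K)-h(W')\ge\frac\alpha2h(K)$. By (P2), this says that $W'$ is $(1-\alpha/2)$-evasive. Part 2 of Claim 8 gives $m\in O(\alpha^{-1}\log(2/\alpha))$ with $h(W'^{\wedge m})\le(1-\delta_0)N'$. Since $h(Z')\ge(1-\delta_0/2)N'$, telescoping with (1) yields
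$$\frac{\delta_0N'}2\le h(Z')-h(Z'\wedge W'^{\wedge m})\le m\cdot g(Z',W')=m\cdot g(Z,W\vee V)\le m\cdot g(Z,W).$$
Hence $h^*(Z\vee W)=h^*(W)-g(Z,W)\le\alpha N-\delta_0N/(4m)$. ∎

*Proof of Theorem 9.* We may assume that $G\ne0$. The hypothesis for $V=0$ then gives $k\ge L$. Let $X$ be the uniform mixture of the $X_j$. It is $\delta$-spread for $\delta=L/k$.

By Claim 8 and constantly many applications of Claim 10, some $Z=m_0X$ with $m_0\in O((k/L)\log k)$ is $(1-\delta_0/2)$-spread. Starting from $W=Z$, apply Claim 11 repeatedly. Each halving of $\alpha$ uses $O(\log(2/\alpha))$ copies of $Z$. After $O(\log^2(N/\xi))$ copies we reach $\alpha\le\xi/(2N)$. So if $c_1$ is large enough,
$$h^*(mX)\le\xi/2\qquad\text{for all }m\ge k/4.$$

We now pass from copies of $X$ to distinct $X_j$. Let $F(a_1,\dots,a_k)=h(a_1X_1\vee\dots\vee a_kX_k)$. By (1), $F$ is concave in each coordinate. With the other coordinates fixed, we thus have $F(a_j)\le F(0)+a_j(F(1)-F(0))$. Consequently, replacing independent Poisson variables $a_j$ of mean $1/2$ by fair bits, one at a time, does not decrease $\mathbb E F$.

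For Poisson variables, $\mathbb EF=\mathbb E\,h(aX)$, where $a$ is Poisson with mean $k/2$. A Chernoff bound gives $\Pr[a<k/4]\le e^{-k/16}$. Therefore
$$\mathbb E_S\,h^*\Big(\bigvee_{j\in S}X_j\Big)\le\xi/2+Ne^{-k/16}\le\xi,$$
where the last step uses $k\ge L$. ∎

## 5 Revealing Process

Let $x=(x_1,\dots,x_k)\sim\mu^k$. Every linear form on the input decomposes as $q(x)=\sum_jq_j(x_j)$. For a space $U$ of forms, let $U[x_j]$ denote the list $(u_j(x_j))_{u\in U}$.

**Definition 3 (Revealing process).** A *revealing process* with $C\ge1$ rounds starts with the empty transcript $\tau_0$ and with $U_0=Q_0=0$. In round $t$, the transcript $\tau_{t-1}$ determines spaces of forms $U_t\subseteq Q_t$ with $U_{t-1}\subseteq U_t$, $Q_{t-1}\subseteq Q_t$ and $\dim Q_t\le C+1$. The transcript $\tau_t$ consists of:

- the previous transcript $\tau_{t-1}$;
- the *answers* $b=(q(x))_{q\in Q_t}$;
- the *revealed values* $U_t[x_1],\dots,U_t[x_k]$.

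For a transcript $\tau$, let $\nu_j^\tau$ be $\mu$ conditioned on the revealed value of block $j$ only. Put $\nu_S^\tau=\prod_{j\in S}\nu_j^\tau$ and $\nu^\tau=\nu^\tau_{[k]}$. The process is *$L$-spread* if, in every round and with entropies computed under $\nu^{\tau_{t-1}}$,
$$\sum_jH(U[x_j]\mid U_t[x_j])\ge L(\dim U-\dim U_t)\qquad\text{whenever }U_t\subseteq U\subseteq Q_t.\tag{3}$$

Fix $0<\zeta\le1/4$, and set $L=c_1\log k\cdot\log^2((C+1)/\zeta^4)$.

Consider a transcript $\tau$ of round $t$. For $S\subseteq[k]$, let $Y_S$ be the linear functional $q\mapsto\sum_{j\in S}q_j(x_j)$ on $Q_t$. Let $G$ be the space of functionals on $Q_t$ that vanish on $U_t$. Under $\nu^\tau$, the functional $Y_S$ lies in a fixed coset of $G$. Let $\varphi_S$ be its density with respect to the uniform distribution on that coset, and let $\kappa_S=\frac12\mathbb E|\varphi_S-1|$ be its distance from uniform. These depend only on $\tau_{t-1}$ and the revealed values in $S$.

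Call $\tau$ *$S$-smooth* if $\kappa_S,\kappa_{\bar S}\le\zeta$, where $\bar S=[k]\setminus S$. Let $w(\tau)$ be the $\mu^k$-probability of the revealed values in $\tau$, divided by $|G|$. Let $w_S(\tau)=w(\tau)$ if $\tau$ is $S$-smooth, and $w_S(\tau)=0$ otherwise.

The spaces are nested, so the event $\tau_t=\tau$ says exactly that the revealed values are those in $\tau$ and $Y_S+Y_{\bar S}=b$. Hence
$$\Pr[\tau_t=\tau,\ x_S=y]=w(\tau)\,\nu_S^\tau(y)\,\varphi_{\bar S}(b+Y_S(y)).\tag{4}$$
Sum this over $y$, using $\varphi\varphi'\ge1-(1-\varphi)^+-(1-\varphi')^+$. We obtain
$$\Pr[\tau_t=\tau]\ge(1-2\zeta)\,w(\tau)\ge w(\tau)/2\qquad\text{for $S$-smooth }\tau.\tag{5}$$
Both formulas hold for every functional $b$ that extends the earlier answers and agrees on $U_t$ with the sum of the revealed values.

**Theorem 12.** *For an $L$-spread process, define*
$$\mathrm{err}_t(S)=\sum_{\tau,y}\big|\Pr[\tau_t=\tau,\ x_S=y]-w_S(\tau)\,\nu_S^\tau(y)\big|.$$
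*Then $\mathbb E_S\,\mathrm{err}_t(S)\le36t\zeta$ for uniformly random $S$. Moreover, for every block $i$,*
$$e_t(i):=\mathbb E\;\mathrm{TV}\big((x_i\mid\tau_t),\ \nu_i^{\tau_t}\big)\le72t\zeta.$$

*Proof.* The case $t=0$ is trivial. Say that $S$ is *bad in round $t$* if $\kappa_S>\zeta$ or $\varphi_S(Y_S)>2$. This event is determined by $\tau_{t-1}$ and $x_S$.

*One round under the product distribution.* Fix $\tau_{t-1}$ and draw $x$ from $\nu^{\tau_{t-1}}$. After translating its components, $X_j=(Y_{\{j\}}\mid U_t[x_j])$ is a source on $G$. The subspaces of $G$ are the annihilators $V$ of the spaces $U$ between $U_t$ and $Q_t$. For such a pair,
$$g(X_j,V)=H(U[x_j]\mid U_t[x_j]),\qquad h^*(V)=\dim U-\dim U_t.$$
So (3) is the hypothesis of Theorem 9, which we apply with $\xi=\zeta^4$. By the inequalities of Pinsker and Jensen, $\mathbb E\,\kappa_S\le\zeta^2$, where the expectation is over $S$ and $x$. Given the revealed values, $\varphi_S(Y_S)>2$ has probability at most $2\kappa_S$. With Markov's inequality, this gives
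$$\mathbb E_S\Pr_{\nu^{\tau_{t-1}}}[S\text{ is bad in round }t]\le\zeta+2\zeta^2\le3\zeta.\tag{6}$$

*The true distribution.* Let $B_t$ be the event that $S$ or $\bar S$ is bad in round $t$, and let $B_0$ be empty. Outside $B_{t-1}$, the transcript $\tau_{t-1}$ is $S$-smooth and the last factor of (4) for round $t-1$ is at most $2$. Applying (4) and (5) to round $t-1$,
$$\Pr[S\text{ bad in round }t,\ \neg B_{t-1}]\le\sum_\tau4\Pr[\tau_{t-1}=\tau]\cdot\Pr_{\nu^\tau}[S\text{ bad in round }t].$$
The law of the transcript does not depend on $S$. So by (6), the right side has average at most $12\zeta$ over $S$. The same holds for $\bar S$. Summing over rounds, $\mathbb E_S\Pr[B_t]\le24t\zeta$.

*Bounding the error.* A transcript that is not $S$-smooth contributes $\Pr[\tau_t=\tau]=\Pr[\tau_t=\tau,B_t]$ to $\mathrm{err}_t(S)$. By (4), a smooth transcript contributes
$$w(\tau)\;\mathbb E_v\big[\varphi_S(v)\,|\varphi_{\bar S}(b+v)-1|\big],$$
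where $v$ is uniform on the coset containing $Y_S$. The points with $\varphi_S(v)\le2$ account for at most $4\zeta w(\tau)$. At the other points, bound the integrand by $\varphi_S(v)\varphi_{\bar S}(b+v)+\varphi_S(v)$. These two terms account for at most $\Pr[\tau_t=\tau,B_t]$ and $2\zeta w(\tau)$, respectively. By (5), $\mathrm{err}_t(S)\le\Pr[B_t]+12\zeta$, which proves the first assertion.

Summing over $y$ shows that $\sum_\tau|\Pr[\tau_t=\tau]-w_S(\tau)|\le\mathrm{err}_t(S)$. So the law of $(\tau_t,x_S)$ is within total variation distance $\mathrm{err}_t(S)$ of $\Pr[\tau_t=\tau]\,\nu^\tau_S(y)$. Thus $e_t(i)\le\mathrm{err}_t(S)$ whenever $i\in S$, which happens with probability $1/2$. ∎

### 5.1 Simulating a tree on one block

Let $T$ be a parity decision tree on $k\ge2$ blocks, padded so that all its leaves have depth $C\ge1$. Given $0<\varepsilon<1/2$, set $\zeta=\varepsilon/(300C^3)$. Then $L\in O(\log k\cdot\log^2(C/\varepsilon))$.

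The *greedy process* of $T$ takes $Q_t$ to be the span of the first $t$ queries of $T$. Among the spaces $U$ with $U_{t-1}\subseteq U\subseteq Q_t$, it takes $U_t$ to maximize
$$2L\dim U-\sum_jH(U[x_j]).$$
The entropies are computed under $\nu^{\tau_{t-1}}$, and ties are broken by a fixed rule. Comparing $U_t$ with larger spaces shows that the process is $2L$-spread. Comparing it with $U_{t-1}$ gives
$$\sum_jH(U_t[x_j])\le2L(\dim U_t-\dim U_{t-1}).\tag{7}$$
The final transcript $\tau_C$ determines the output of $T$.

**Theorem 13 (Simulation Theorem).** *There is a randomized parity decision tree of depth $O((1+LC/k)/\varepsilon)$ with the following property. On input $y\sim\mu$ it outputs a pair $(i,\tau)$ such that $(i,\tau,y)$ is within total variation distance $\varepsilon$ of $(i,\tau_C,x_i)$. In the latter triple, $i$ is uniform in $[k]$ and independent of $x\sim\mu^k$.*

We need a standard kind of compression, which combines tree balancing with noisy search [FRPU94]. See [ABB26] for compression of ordinary decision trees. The proof is in Appendix C.

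**Claim 14.** *Suppose that a randomized parity decision tree with coins $\rho$ reaches the leaf $\lambda$ on $y\sim\mu$, and that $H(\lambda\mid\rho)\le I$. Then a randomized parity decision tree of depth $O((I+1)/\varepsilon)$ can draw $\rho$ and output $\lambda$ with error probability at most $\varepsilon$.*

*Proof of Theorem 13.* Consider the following algorithm $\mathcal A$.

> **Algorithm $\mathcal A$** on input $y$. Choose $i\in[k]$ uniformly. For $t=1,\dots,C$:
>
> 1. Compute $U_t$ from the current transcript $\tau_{t-1}$.
> 2. Treating $y$ as block $i$, query $r=U_t[y]$.
> 3. Sample $\tau_t$ from its law in the greedy process, conditioned on $\tau_{t-1}$ and on $U_t[x_i]=r$. Abort if this event has probability zero.
>
> Output $(i,\tau_C)$.

*Accuracy.* Fix $i$. Suppose that round $t$ of $\mathcal A$ starts from the true law of $(\tau_{t-1},x_i)$. It then produces $\tau_t$ with its true law. However, given $\tau_t$, the input has law $(x_i\mid\tau_{t-1},r)$ in place of $(x_i\mid\tau_t)$.

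The distribution $\nu_i^{\tau_t}$ depends only on $(\tau_{t-1},r)$, which is a function of $\tau_t$. By convexity, both conditional laws are within $e_t(i)$ of it on average. So the round introduces error at most $2e_t(i)$. By Theorem 12, the total error is at most $144C^2\zeta\le\varepsilon/(2C)$.

*Cost.* Condition on the coins of $\mathcal A$ and on its query answers before round $t$. The only resulting constraint on $y$ is the value of $U_{t-1}[y]$, so $y$ has law exactly $\nu_i^{\tau_{t-1}}$. By the chain rule, the entropy of the leaf of $\mathcal A$ given its coins is the expectation of
$$c_i:=\sum_tH_{\nu_i^{\tau_{t-1}}}(U_t[x_i])$$
over a run of $\mathcal A$, where the sum stops at an abort. The $t$-th term is at most $\dim U_t-\dim U_{t-1}$, so $0\le c_i\le C$.

In the greedy process, (7) gives $\sum_ic_i\le2LC$ on every transcript. By the accuracy bound, the entropy is therefore at most $2LC/k+1$. Now apply Claim 14 with error $\varepsilon/2$. ∎

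## 6 The Direct Sum Theorem

*Proof of Theorem 2.* Run the tree of Theorem 13 to obtain $(i,\tau)$. Output the $i$-th coordinate of the answer that $T$ gives on $\tau$. The error under $\mu$ is at most $\varepsilon_0+\varepsilon$. Fixing the coins gives a deterministic tree with the same guarantees. ∎

*Proof of Theorem 1.* Let $C=\mathsf R(f^k)$. Choose inputs $a_0,a_1$ with $f(a_0)\neq f(a_1)$. A tree of depth $C$ is correct on at most $2^C$ of the inputs in $\{a_0,a_1\}^k$. So $2^{C-k}\ge2/3$, and hence $C\ge k$.

For every $\mu$, some deterministic tree of depth $C$ computes $f^k$ under $\mu^k$ with error at most $1/3$. Theorem 2 with $\varepsilon=1/9$, together with Fact 4, gives
$$\mathsf R(f)\in O\big((C/k)\log k\cdot\log^2(2C)\big).\tag{8}$$
If $C\ge k\,\mathsf R(f)$, there is nothing to prove. Otherwise $\log(2C)\le2\log(k\,\mathsf R(f))$, and the theorem follows from (8). ∎

## 7 The XOR Lemma

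*Proof of Theorem 3.* Let $C=\mathsf R(f^{\oplus k})\ge1$ and $\varepsilon=1/100$, and take $\zeta$ and $L$ as in Section 5.1. We first show that
$$\mathsf R(f)\in O(1+LC/k).\tag{9}$$
Fixing all blocks but one shows that $\mathsf R(f)\le C$, so we may assume $k\ge2L$. Fix $\mu$, and let $T$ be a tree of depth $C$ that computes $f^{\oplus k}$ under $\mu^k$ with error at most $1/3$.

Run the greedy process of $T$. Call $\tau_{C-1}$ *predictive* if some $q\in Q_C$ satisfies, under $\nu^{\tau_{C-1}}$,
$$\sum_jH\big(f(x_j)+q_j(x_j)\;\big|\;U_C[x_j]\big)<L.\tag{10}$$
Let $p$ be the probability that $\tau_{C-1}$ is predictive.

*Predictive transcripts are common.* Append the bit $f(x_j)$ to each block $x_j$. Let $q^*$ be the form that sums the appended bits, so $q^*(x)=f^{\oplus k}(x)$ and $q^*\notin Q_C$. Modify the last round as follows: if $\tau_{C-1}$ is not predictive, replace $Q_C$ by $Q_C+\langle q^*\rangle$ and keep the same $U_C$.

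The modified process is $L$-spread. To see this, take $U\supseteq U_C$ in the enlarged space with $U\not\subseteq Q_C$, and let $a=\dim U-\dim U_C$. If $a=1$, then (3) holds because (10) fails for every $q$. If $a\ge2$, then the subspace $U\cap Q_C$ already supplies entropy $2L(a-1)\ge La$.

For a final transcript $\tau$ of the modified process, let $\chi(\tau)=0$ if $\tau_{C-1}$ is predictive. Otherwise let $\chi(\tau)=1$ if the output of $T$ equals $b(q^*)$, and $\chi(\tau)=-1$ if it does not.

On a non-predictive transcript, flip $b(q^*)$ while keeping $b$ fixed on the original $Q_C$. This preserves $w$, smoothness and the output of $T$. By (5), it maps smooth transcripts to transcripts of positive probability. So $\sum_\tau\chi(\tau)w_S(\tau)=0$ for every $S$, and Theorem 12 gives $|\mathbb E\chi|\le36C\zeta\le\varepsilon$. The correlation of $T$ with $f^{\oplus k}$ is at least $1/3$, so $p\ge1/3-\varepsilon$.

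*An algorithm for $f$.* On input $y$, obtain $(i,\tau)$ from Theorem 13 for the unmodified process. If $\tau_{C-1}$ is not predictive, output a random bit. Otherwise, take the first $q$ that satisfies (10). Guess the value of $f(y)+q_i(y)$ that is more likely under $\nu_i^{\tau_{C-1}}$, given the revealed value of block $i$ in $\tau$. Then query $q_i(y)$ and output the resulting guess for $f(y)$.

A bit of entropy $H$ can be guessed with error at most $H/2$. So if the input had law $\nu_i^{\tau_{C-1}}$, then on a predictive transcript the error averaged over $i$ would be at most $L/(2k)\le1/4$. Passing to the actual run costs $e_{C-1}(i)\le\varepsilon$ by Theorem 12, and another $\varepsilon$ by Theorem 13. The success probability is therefore at least
$$\tfrac12+\tfrac p4-2\varepsilon>\tfrac59.$$
Fact 4 now gives (9).

*Removing the additive constant.* If $\mathsf R(f)$ exceeds a large enough constant, then (9) implies (8).

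Suppose instead that $f$ is total and not affine. Then $f$ has an odd number of ones on some two-dimensional affine subspace. Under the uniform distribution on the $k$-th power of that subspace, every parity has correlation $\pm2^{-k}$ with $f^{\oplus k}$. The $\pm1$-valued output of a tree of depth $C$ is a linear combination of parities of total absolute weight at most $2^C$. So $2^{C-k}\ge1/3$. With $C\ge1$ this gives $C\ge k/3$, and again (9) implies (8).

In both cases we conclude as in the proof of Theorem 1. ∎

## Appendix A. Proof of Claim 7

**(P1), (P2).** Given $x+y$, the vectors $x$ and $y$ are translates of each other. So $\wedge$ is commutative. A threefold $\wedge$ in either bracketing is $x_1$ conditioned on all pairwise sums and all side information, so $\wedge$ is associative. Both properties are clear for $\vee$.

Extra side information for an argument is extra side information for the result, which gives monotonicity. The source $X\wedge Y$ is a conditioning of $X$, and $X=(x+y\mid y,z,z')$ is a conditioning of $X\vee Y$. Conditioning does not increase entropy. Property (P2) is the chain rule for $H(x,y\mid z,z')$.

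**(P3).** Apart from the side information, the left side is $(x+y\mid x+x',y+y')$ and the right side is $(x+y\mid x+x'+y+y')$.

**(P4), (P5).** The components of $X\vee V$ are $V$-invariant, so they are distributions on $G/V$ with entropy increased by $\dim V$. We have $X\wedge V=(x\mid x\bmod V,z)$, whose components can be translated into $V$. The remaining assertions follow directly from the definitions.

**(P6).** This is the endgame argument of [GGMT25]. Take four independent copies $(x_j,z_j)$ of $(x,z)$. Put
$$a=x_1+x_2,\qquad b=x_2+x_3,\qquad\Sigma=(x_1+x_2+x_3+x_4,\ z_1,\dots,z_4).$$
Then $2X\wedge2X=(a\mid\Sigma)$, while $M:=2(X\wedge X)=(a\mid a+b,\Sigma)$. Thus $\sigma(X)=I(a;a+b\mid\Sigma)$.

The four copies are exchangeable. So $I(a;b\mid\Sigma)=\sigma(X)$, and $a$, $b$, $a+b$ have equal entropies given $\Sigma$. Let $M_\omega$ be the law of $a$ given $(a+b,\Sigma)=\omega$. The corresponding law of $b$ is a translate of $M_\omega$. Applying Fact 6 for each value of $\Sigma$ and averaging, we get $\mathbb E_\omega\,d(M_\omega,M_\omega)\le3\sigma(X)$. Fact 5 now supplies the subspaces $K_\omega$. ∎

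## Appendix B. Proof of Claim 8

This appendix uses only (P1)–(P6) and their consequences (1) and (2). Let $s(X)=h(X\wedge X)$. By (P2),
$$h(2X)=2h(X)-s(X),\qquad\sigma(X)=s(2X)+s(X\wedge X)-2s(X).\tag{11}$$
Induction with (P3) gives $m(X\wedge X)\preceq mX\wedge mX$.

**Claim 15.** *If $2Y$ is $\theta$-evasive and $m$ is a positive integer with $\theta m\le1$, then*
$$s(2mY)\ge m\Big[(1-\theta m)\big(2s(Y)-s(Y\wedge Y)\big)-72\sigma(Y)\Big].$$

*Proof.* Take $M$ and the $K_\omega$ from (P6) for $Y$. Let $K$ be the corresponding mixture of the $K_\omega$, and put $\beta=36\sigma(Y)$. By (2) and (P4), every source $W$ satisfies $|h(M\vee W)-h(K\vee W)|\le\beta$.

Since $M\preceq2Y$, the source $M$ is $\theta$-evasive. Each $jK$ is a mixture of subspaces, so $h(M\wedge jK)\le\theta\,h(jK)$. For $0\le j<m$, it follows that
$$h((j+1)K)-h(jK)\ge g(M,jK)-\beta\ge h(M)-\theta\,h(mK)-\beta.$$
Summing over $j$ gives $(1+\theta m)\,h(mK)\ge m(h(M)-\beta)$. Hence $h(mK)\ge m[(1-\theta m)h(M)-\beta]$. Replacing the summands $K$ by $M$ one at a time loses at most $m\beta$.

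Finally, $mM\preceq m(2Y\wedge2Y)\preceq2mY\wedge2mY$, so $h(mM)\le s(2mY)$. Also $h(M)\ge h(2(Y\wedge Y))=2s(Y)-s(Y\wedge Y)$. ∎

**Claim 16.** *Let $J$ be a sufficiently large integer and $r=\lceil\sqrt J\rceil$. If $2^rX$ is $2^{-J}$-evasive, then $s(X)\le(2/J+O(J^{-4/3}))\,h(X)$.*

*Proof.* Let $\eta_j$ be the supremum of $s(Y)/h(Y)$ over the sources $Y$ for which $h(Y)>0$ and $2^jY$ is $2^{-J}$-evasive. Set $\eta_j=0$ if there are none. Then $1\ge\eta_0\ge\eta_1\ge\cdots$. We must bound $\eta_r$, and we may assume that $\eta_r\ge1/J$.

Put $\gamma=J^{-1/3}$. Since $(1+\gamma)^r\ge J$, some $j\in[r]$ satisfies $\eta_{j-1}\le(1+\gamma)\eta_j$. Write $\eta=\eta_j\ge\eta_r$. Choose $Y$ admissible for $\eta_j$ with $\eta\,h(Y)\le(1+\gamma)s(Y)$.

The sources $2^{j-1}(2Y)$ and $2^j(Y\wedge Y)$ are both $2^{-J}$-evasive. Therefore
$$s(2Y)\le(1+\gamma)\eta\,h(2Y),\qquad s(Y\wedge Y)\le\eta\,h(Y\wedge Y)=\eta\,s(Y).$$
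By (11) and (P2),
$$\sigma(Y)\le2(1+\gamma)\eta\,h(Y)-2s(Y)\le O(\gamma)\,s(Y).$$

By (11), the quantity $h(2^iY)/2^i$ drops by $s(2^iY)/2^{i+1}$ when $i$ increases by one. Since $j\ge1$, the source $2Y$ is $2^{-J}$-evasive. Apply Claim 15 with $m=2^{i-1}$ for $i=1,\dots,J$:
$$h(Y)\ge\sum_{i=1}^J\frac{s(2^iY)}{2^{i+1}}\ge\frac{(J-1)(2-\eta)s(Y)-72J\sigma(Y)}4\ge\frac J4\big(2-\eta-O(\gamma)\big)s(Y).$$
Hence $\eta\le4(1+\gamma)\big/\big(J(2-\eta-O(\gamma))\big)$. Since $\eta\le1$, this first gives $\eta\in O(1/J)$. Substituting back gives $\eta\le(2/J)(1+O(\gamma))$. ∎

*Proof of part 1 of Claim 8.* Let $X$ be $\delta$-spread, with $\ell=\log(1/\delta)$ sufficiently large. We show that
$$2X\text{ is }\delta'\text{-spread, where }\delta'=2\delta\big(1-1/\ell-O(\ell^{-4/3})\big).\tag{12}$$
The hypothesis passes to quotients, so it suffices to prove $h(2X)\ge\delta'N$. We may assume $h(X)\le2\delta N$.

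Put $J=\lfloor\ell-3\sqrt\ell\rfloor$, $r=\lceil\sqrt J\rceil$ and $W=2^rX$. Choose a subspace $V$ maximizing $h(W\wedge V)-2^{-J}h(V)$. Comparison with the zero subspace gives
$$h(V)\le2^Jh(W)\le2^{J+r+1}\delta N\le2^{-\sqrt\ell}N.$$
For every subspace $V'\supseteq V$, (P2) and maximality give
$$h((W\vee V)\wedge V')-h(V)=h(W\wedge V')-h(W\wedge V)\le2^{-J}(h(V')-h(V)).$$
Let $X'$ be the image of $X$ in $G/V$. The last display says that $2^rX'$ is $2^{-J}$-evasive. By Claim 16 and the spreadness of $X$,
$$h(2X)\ge g(2X,V)=h(2X')\ge\big(2-2/J-O(J^{-4/3})\big)\,\delta\,(1-2^{-\sqrt\ell})N.$$
Since $1/J=1/\ell+O(\ell^{-3/2})$, this proves (12).

Now suppose that a source is $(a\,i\,2^{-i})$-spread, where $a\in[1/2,1]$ and $i$ is a large integer. Then $\ell=i-\log i+O(1)$, so $1/\ell=1/i+O(i^{-4/3})$. By (12), its double is $(a'(i-1)2^{-(i-1)})$-spread, where $a'=a(1-c'i^{-4/3})$ for an absolute constant $c'$.

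Choose a large constant $i_0$ such that $\prod_{i>i_0}(1-c'i^{-4/3})\ge1/2$, and put $\delta_0=i_02^{-i_0-1}$. Given any $\delta\in(0,1]$, let $i\ge i_0$ be least with $i2^{-i}\le\delta$. Start with $a=1$ and double $i-i_0$ times. The resulting source is $\delta_0$-spread, and $m=2^{i-i_0}\in O(\delta^{-1}\log(2/\delta))$. ∎

## Appendix C. Proof of Claim 14

Draw $\rho$, and put $I'=2(I+1)/\varepsilon$. Call a leaf of the resulting tree *heavy* if it has $\mu$-probability at least $2^{-I'}$. There are at most $2^{I'}$ heavy leaves. By Markov's inequality, $\lambda$ is heavy except with probability $\varepsilon/2$.

Give each heavy leaf weight $1$ and every other leaf weight $0$. Repeat the following step, stopping arbitrarily if all weights vanish.

1. Let $v$ be the deepest node whose subtree holds more than half of the total weight.
2. Test two independent, uniformly random linear combinations of the equations on the path to $v$.
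3. If either test fails, set all weights in the subtree of $v$ to zero.
4. Otherwise, halve all weights outside that subtree. If $v$ is internal, also make its query, and set to zero the weights under the child that is not taken.

Each step uses at most three queries. Suppose that $\lambda$ is heavy, so its weight stays positive. Let $\Psi$ be the total weight of the other leaves divided by the weight of $\lambda$. There are three cases.

- If $v=\lambda$, then $\Psi$ is halved.
- If $v$ is a proper ancestor of $\lambda$, the weight of $\lambda$ is unchanged. The leaves outside the child taken hold at least half of the total weight, and they lose at least half of it. So $\Psi$ is multiplied by at most $3/4$.
- If $y$ does not reach $v$, then with probability $3/4$ a test fails and $\Psi$ is at least halved. Otherwise $\Psi$ at most doubles.

In every case, $\Psi$ is multiplied by at most $7/8$ in expectation. Initially $\Psi\le2^{I'}$, so after $O(I')$ steps $\mathbb E\Psi\le\varepsilon/2$. Output the leaf of largest weight. It is $\lambda$ whenever $\Psi<1$, so the total error is at most $\varepsilon$. ∎
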